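\documentclass[reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The Benjamin-Ono Riemann problem with periodic states]{The Riemann problem for the Benjamin-Ono equation with arbitrary periodic states}
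\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the long-time behaviour of the Benjamin-Ono equation for initial data that approach one smooth periodic function at $-\infty$ and another one at $+\infty$. The two functions may have any size, unrelated periods, and infinitely many spectral gaps. The solution stays bounded for all times. Along the ray $x=-2\mu t$ it approaches an explicit family of quasi-periodic waves, whose Lax spectrum consists of the left spectrum below $\mu$ and the right spectrum above $\mu$. On countably many rays a soliton may be superposed. The proof rests on a sharp inequality for the spectral measures of the Lax operator, which replaces the missing conservation laws.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the large-time behaviour of real-valued solutions to the Benjamin-Ono equation
\begin{equation}\label{eq_bo}
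\begin{cases}
u_t-|D|u_x+(u^2)_x=0,\\
u(0,\cdot)=u_0
\end{cases}
\end{equation}
on the line, where $|D|$ is the Fourier multiplier with symbol $|\xi|$. The equation models long internal waves in a deep stratified fluid \cite{Ben,DA,Ono}.

The dynamics are now well understood in two settings. Localized solutions resolve into solitons and radiation \cite{GGM}, and spatially periodic solutions are almost periodic in time \cite{GK}. Other bounded solutions have infinite mass and energy, and much less is known about them. J\"ockel \cite{Joc} proved local well-posedness for a class containing bores and decaying perturbations of periodic functions. (His sign convention is obtained by passing to $-u(t,-x)$.)

Both kinds of data are special cases of the Riemann problem, in which two wave trains occupy the two ends of the line. We study this problem for arbitrary smooth periodic states. Thus, let $b_\pm\in C^\infty(\R)$ be real-valued with periods $2\pi/k_\pm$, and let $u_0\in C^\infty(\R)$ be real-valued with
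\begin{equation}\label{as_data}
\partial_x^j(u_0-b_\pm)(x)=O(|x|^{-N})\quad\text{as }x\to\pm\infty,\qquad\text{for all }j,N.
\end{equation}

The result is stated in terms of the Lax operator $L_vf=-if_x-\Pi(vf)$. It acts on the Hardy space $L^2_+(\R)$, and $\Pi$ is the orthogonal projector onto that space. The spectra $\Sigma_\pm:=\spec L_{b_\pm}$ are \emph{band sets}. By this we mean sets
\[
\Sigma=\bigcup_{j=0}^J[\alpha_j,\beta_j],\qquad \alpha_0<\beta_0<\alpha_1<\beta_1<\cdots,\qquad 0\le J\le\infty,
\]
such that $\inf_j(\beta_j-\alpha_j)>0$ and $\alpha_j-\beta_{j-1}=O((1+|\alpha_j|)^{-N})$ for all $N$. If $J<\infty$, the last band is $[\alpha_J,\infty)$. For $\mu\in[-\infty,\infty]$ we splice the two spectra at $\mu$ and obtain the band set
\begin{equation}\label{d_splice}
\Sigma(\mu):=\overline{\big(\Sigma_-\cap(-\infty,\mu)\big)\cup\big(\Sigma_+\cap(\mu,\infty)\big)}.
\end{equation}

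Each band set carries an explicit family of waves. Define $a_j>0$ by
\begin{equation}\label{d_m}
m_\Sigma(\kappa):=\frac1{\alpha_0-\kappa}\prod_{j\ge1}\frac{\beta_{j-1}-\kappa}{\alpha_j-\kappa}=\sum_{j\ge0}\frac{a_j^2}{\alpha_j-\kappa}.
\end{equation}
Then $a=(a_j)$ is a unit vector in $\ell^2$. Also $\alpha a=(\alpha_ja_j)\in\ell^2$, because $a_j^2\lesssim\alpha_j-\beta_{j-1}$. For phases $\theta=(\theta_k)_{0\le k<J}$ and $z$ in the upper half-plane $\C_+$, set
\[
M_{jk}:=\frac{a_j}{(\alpha_j-\beta_k)\sqrt{m_\Sigma'(\beta_k)}},\qquad (Z_\theta(z)y)_k:=e^{i(\beta_k-\alpha_k)z+i\theta_k}y_k\qquad(0\le k<J).
\]
Since $m_\Sigma(\beta_k)=0$, the columns of $M$ are orthonormal. Moreover $\|Z_\theta(z)\|<1$, so
\begin{equation}\label{d_wave}
v_{\Sigma,\theta}(z):=\la\alpha a,a\ra-2\Re\big\la(1-MZ_\theta(z))^{-1}a,\alpha a\big\ra
\end{equation}
is harmonic in $\C_+$. Let $\cT(\Sigma)$ be the set of bounded uniformly continuous functions on $\R$ whose Poisson extension is $v_{\Sigma,\theta}$ for some $\theta$. For $J=0$ this is the constant $-\alpha_0$. For $J=1$ these are the periodic travelling waves
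\begin{equation}\label{eq_one}
-\alpha_1+\frac{k(1-r^2)}{1+2r\cos(kx+\theta_0)+r^2},\qquad k=\beta_0-\alpha_0,\qquad r^2=\frac{\alpha_1-\beta_0}{\alpha_1-\alpha_0}.
\end{equation}
In general, \eqref{d_wave} is a resolvent form of the $J$-phase waves of \cite{DK,GK}.

We also need solitons on such waves. For $\mu\notin\Sigma$, let $\cS_\mu(\Sigma)$ be the set of bounded uniformly continuous $v$ with three properties: $\spec L_v=\Sigma\cup\{\mu\}$, the eigenvalue $\mu$ is simple, and all locally uniform limits of $v(y+\cdot)$ as $|y|\to\infty$ belong to $\cT(\Sigma)$. Finally, let $\cE$ be the countable set consisting of the band edges of $\Sigma_\pm$ and the eigenvalues of $L_{u_0}$ outside $\Sigma_-\cup\Sigma_+$.

\begin{thm}\label{t_main}
Assume \eqref{as_data}.

$(a)$ The solution of \eqref{eq_bo} is global and $\sup_{t\ge0}\|u(t)\|_{L^\infty}<\infty$.

$(b)$ Let $t_n\to\infty$ and $x_n\in\R$ with $-x_n/(2t_n)\to\mu\in[-\infty,\infty]$. Then $u(t_n,x_n+\cdot)$ has a locally uniformly convergent subsequence. Every such limit belongs to $\cT(\Sigma(\mu))$ or to $\cS_\mu(\Sigma(\mu))$. The second alternative requires $\mu\in\cE$.

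$(c)$ Each eigenvalue $\mu\notin\Sigma_-\cup\Sigma_+$ of $L_{u_0}$ produces exactly one soliton. That is, there is a function $x_\mu(t)=-2\mu t+o(t)$ such that the limits in $(b)$ belong to $\cS_\mu(\Sigma(\mu))$ if $x_n-x_\mu(t_n)$ is bounded, and to $\cT(\Sigma(\mu))$ if $|x_n-x_\mu(t_n)|\to\infty$.
\end{thm}

The points $x_n$ are arbitrary, so the theorem covers the whole line, including all transition regions. Although $J$ is typically infinite, the limits have few frequencies.

\begin{cor}\label{c_main}
Let $\mu\in\R\setminus\cE$ and $x(t)=-2\mu t+o(t)$. Then, for every $R>0$,
\[
\lim_{t\to\infty}\ \inf_{v\in\cT(\Sigma(\mu))}\ \sup_{|y|\le R}|u(t,x(t)+y)-v(y)|=0.
\]
Every $v\in\cT(\Sigma(\mu))$ is almost periodic with frequencies in $\Z k_-+\Z k_++\Z k_*$. Here $k_*$ is the length of the bounded band of $\Sigma(\mu)$ containing $\mu$, and $k_*=0$ if there is no such band.
\end{cor}

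Thus the half-plane $t>0$ splits into a fan of sectors. Where $\mu=-x/(2t)$ lies in both of the sets $\Sigma_\pm$ or in neither, $\Sigma(\mu)$ is locally constant. Where $\mu$ lies in exactly one of them, a single band edge moves, and it equals $-x/(2t)$. These are the plateaus and simple waves of Whitham's modulation theory.

For example, two travelling waves \eqref{eq_one} generate a three-phase region if the unbounded band of $\Sigma_-$ begins below $\Sigma_+$. For $b_-=b_+$ we have $\Sigma(\mu)=\Sigma_+$ on all rays. For constant states $c_\pm$ and $c=x/(2t)$ between them, the limit is the rarefaction $v=c$ if $c_-<c_+$. If $c_->c_+$, it is the undular bore \eqref{eq_one} with $(\alpha_0,\beta_0,\alpha_1)=(-c_-,-c,-c_+)$.

We do not determine the phases $\theta$ as functions of $(t,x)$, and we obtain no rate of convergence. If $\mu$ is a band edge, we do not decide which alternative in $(b)$ occurs.

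\subsection{Review of the literature}
Sharp well-posedness in $H^s(\mathbb T)$ and $H^s(\R)$ is due to G\'erard, Kappeler, and Topalov \cite{GKT} and to Killip, Laurens, and Vi\c san \cite{KLV}. Global solutions for bores were constructed by I\'orio, Linares, and Scialom \cite{ILS} and by Gallo \cite{Gal}. For periodic backgrounds see \cite{Joc}, and for quasi-periodic data see \cite{AA,Pap}. These works on non-decaying data do not describe the solution at large times.

Recent progress on large times comes from G\'erard's explicit formula \cite{Ger}; see the survey \cite{GGM2}. Gassot, G\'erard, and Miller \cite{GGM} used it to prove soliton resolution for localized data. Related results for decaying data are in \cite{BKV,GG,PT}, and the stability of periodic waves is studied in \cite{CGP}.

The modulation theory of \eqref{eq_bo} is due to Dobrokhotov and Krichever \cite{DK}. It was applied formally to a step between constants in \cite{Mat,JMS}, following Gurevich and Pitaevskii \cite{GP}. Blackstone, Gassot, G\'erard, and Miller \cite{BGGM} justified it in the small-dispersion limit for decaying rational data. For the Korteweg-de Vries equation, steps between finite-gap states were studied in \cite{BS}. Riemann-Hilbert methods give asymptotics for constant states \cite{EGKT} and for a single finite-gap background \cite{MT}. We know of no earlier result on the long-time behaviour of \eqref{eq_bo} with two different non-constant states.

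\subsection{Sketch of the proof}
The Lax pair gives unitary operators $V(t)$ with
\[
V^*L_{u(t)}V=L_{u_0},\qquad V^*XV=X-2tL_{u_0},
\]
where $X$ is multiplication by $x$. The second relation is the heart of G\'erard's formula \cite{Ger}. It says that a state of energy $\lambda$ observed at $(t,x)$ started near $x+2t\lambda=2t(\lambda-\mu)$. So it comes from $b_-$ if $\lambda<\mu$ and from $b_+$ if $\lambda>\mu$. In this way the Bloch waves of $b_\pm$ yield approximate Bloch waves for $u(t)$ on $\Sigma(\mu)$.

The difficulty is to recover the solution from this information. No conserved quantity bounds it, and nothing is known a priori near the infinitely many band edges. We use the identity behind Hardy's inequality, which holds for $L_v$ with no dependence on $v$ (Lemma \ref{l_hardy}). It is a relative of Wu's identity for eigenfunctions \cite{Wu}. We deduce that the spectral measure $\nu$ of $L_{u(t)}$ at a point has an almost constant density $\rho$ on each band $(\alpha,\beta)$, and that essentially
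\[
\int_{\R\setminus(\alpha,\beta)}\frac{d\nu(\lambda)}{(\lambda-\kappa)^2}\le\rho\Big(\frac1{\kappa-\alpha}+\frac1{\beta-\kappa}\Big),\qquad\alpha<\kappa<\beta.
\]
The sharp constant forces $\rho$ to change little across a short gap. Chaining over all gaps and using a trace formula, we get bounds and compactness for $u(t)$, uniformly in time.

The same inequality shows that the Bloch waves of a local limit are complete. An isometry argument from interpolation theory, see \cite{AM}, then gives \eqref{d_wave}. The idea of identifying local limits through a spectral rigidity property is modelled on Remling's theorem \cite{Rem}.

\subsection{Structure of the paper}
Section \ref{s_pre} contains notation and global existence. In Section \ref{s_sat} we prove the basic inequality and classify the possible limits. Section \ref{s_app} constructs approximate Bloch waves, and Section \ref{s_bnd} derives the uniform bounds. Section \ref{s_eig} treats isolated eigenvalues. The proof of Theorem \ref{t_main} is completed in Section \ref{s_proof}.

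\section{Preliminaries}\label{s_pre}
We write $D=-i\partial_x$, $\la f,g\ra=\int f\bar g$, and $\|f\|=\|f\|_{L^2}$. The Fourier transform is unitary, and $\check g$ denotes the inverse transform. We set $H^\infty=\bigcap_NH^N$, and $C_b^\infty$ is the space of smooth functions with all derivatives bounded. On $C_b^\infty$ the operator $|D|$ is defined by its singular integral.

\subsection{The Lax operator}
Let $L^2_+$ and $H^s_+$ consist of the functions with Fourier support in $[0,\infty)$, and let $\Pi_-=1-\Pi$. For real $v\in L^\infty$ put $T_vf=\Pi(vf)$. Then $L_v=D-T_v$ is self-adjoint on $H^1_+$, and $L_v\ge-\|v\|_{L^\infty}$. The domain of $X$ is $D(X)=\{f\in L^2_+:xf\in L^2\}$. If $v_n\to v$ boundedly and locally uniformly, then $T_{v_n}\to T_v$ strongly. Hence
\begin{equation}\label{eq_src}
F(L_{v_n})\to F(L_v)\quad\text{strongly, for every bounded continuous }F.
\end{equation}

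For $\Im z\ge0$ define $e_z$ by $\hat e_z(\xi)=e^{-i\xi\bar z}1_{\xi>0}$, so that $\la f,e_z\ra=\sqrt{2\pi}f(z)$. For real $x$ we have $e_x\in H^{-1}_+$. For $z\in\C_+$ we have $e_z(x)=i(2\pi)^{-1/2}(x-\bar z)^{-1}$. Let
\[
\fv(z)=\frac1{2\pi i}\int v(x)\Big(\frac1{x-z}-\frac x{1+x^2}\Big)dx,
\]
so that $2\Re\fv$ is the Poisson extension of $v$. Partial fractions give, for $z,z'\in\C_+$ and $s=-i(z-\overline{z'})$,
\begin{equation}\label{eq_ker}
\la e_{z'},e_z\ra=\frac1s,\qquad\la De_{z'},e_z\ra=\frac1{s^2},\qquad\la T_ve_{z'},e_z\ra=\frac{\fv(z)+\overline{\fv(z')}}s.
\end{equation}

\subsection{Periodic potentials}
Let $b$ be smooth and real with period $2\pi/k$. Let $L_b^{\rm per}$ be the operator $D-T_b$ on the periodic Hardy space with normalized measure. We use the following results of \cite{GK,GKT}, after rescaling and adding a constant to $b$. The spectrum of $L_b^{\rm per}$ consists of simple eigenvalues $\lambda_j$, $j\ge0$, with
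\[
0\le\lambda_j-\lambda_{j-1}-k=O(j^{-N})\quad\text{for all }N,
\]
and
\begin{equation}\label{eq_gen}
m_b(\lambda):=\la(L_b^{\rm per}-\lambda)^{-1}1,1\ra=\frac1{\lambda_0-\lambda}\prod_{j\ge1}\frac{\lambda_{j-1}+k-\lambda}{\lambda_j-\lambda}.
\end{equation}
By ellipticity, the normalized eigenfunctions satisfy $\|\varphi_j\|_{C^N}\lesssim_N(1+|\lambda_j|)^{N+1}$.

Let $\phi\in L^2(\R)$ have Fourier support in $[0,k]$. The function $(D-b-\lambda_j)\varphi_j$ has only frequencies $\le-k$. Therefore
\begin{equation}\label{eq_bloch}
\varphi_j\phi\in H^\infty_+,\qquad\|\varphi_j\phi\|=\|\phi\|,\qquad L_b(\varphi_j\phi)=\varphi_j(D+\lambda_j)\phi.
\end{equation}
These subspaces decompose $L^2_+$ orthogonally. Thus $\spec L_b$ is the union of the \emph{Bloch intervals} $[\lambda_j,\lambda_j+k]$, and it is a band set. By \eqref{eq_gen}, $m_b>0$ on $\R\setminus\spec L_b$.

\subsection{Global solutions}
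Fix smooth $\chi_\pm$ with $\chi_-+\chi_+=1$ and $\chi_\pm=1$ near $\pm\infty$. Let $b_\pm(t)$ be the global periodic solutions with data $b_\pm$, and put $b(t)=\chi_-b_-(t)+\chi_+b_+(t)$. By a solution we mean a function $u=b+r$ with $r\in C([0,T];H^\infty)$ solving \eqref{eq_bo}. As in \cite{Joc}, $r$ satisfies
\[
r_t-|D|r_x+(r^2)_x+2(br)_x+f_b=0,\qquad f_b=b_t-|D|b_x+(b^2)_x.
\]
The kernel of $|D|\partial_x$ is $O(|x|^{-3})$. So $f_b$ and its derivatives are $O(|x|^{-2})$, and $f_b\in C(\R;H^\infty)$. The classical energy method \cite{Kat} gives a unique local solution, which continues as long as $\|u(t)\|_{C^1}$ stays bounded. The next two lemmata therefore imply global existence.

\begin{lem}\label{l_lax}
There are unitary operators $V(t)$ on $L^2_+$, mapping $H^\infty_+$ onto itself, with $L_{u(t)}V(t)=V(t)L_{u_0}$. For $f\in H^\infty_+$ we have $f\in D(X)$ if and only if $V(t)f\in D(X)$, and then
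\begin{equation}\label{eq_X}
XV(t)f=V(t)(X-2tL_{u_0})f.
\end{equation}
\end{lem}

\begin{lem}\label{l_poly}
For every $N$, the norms $\|u(t)\|_{C^N}$ and $\|V(t)\|_{H^N_+\to H^N_+}$ are bounded by $C_N(1+t)^{C_N}$, where $C_N$ depends only on $u_0$ and $N$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{l_lax}]
Let $B_u=i(T_{|D|u}-T_u^2)$. For $u\in H^\infty$ we have the Lax identity $[B_u,L_u]=-T_{|D|u_x-(u^2)_x}$; see \cite{Wu,Ger}. It extends to $u\in C_b^\infty$ by cutting off $u$ and taking strong limits. The operator $B_u$ is skew-adjoint and bounded on each $H^N_+$. If $U'=B_{u(t)}U$ and $U(0)=1$, then $L_{u(t)}U=UL_{u_0}$. Set $V=U\exp(itL_{u_0}^2)$. Then $V'=PV$ with
\[
P=B_u+iL_u^2=iD^2-2iDT_u+iT_{Du+|D|u}.
\]

Let $S$ be multiplication by $e^{isx}$, $s>0$. From $DS=S(D+s)$ and $S^*T_uS=T_u$ we get $S^*PS=P+2isL_u+is^2$. The function $Du+|D|u$ has only non-negative frequencies, and $1-SS^*=1_{[0,s]}(D)$. Hence, for $g\in H^\infty_+$,
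\[
\|(1-SS^*)PSg\|=2\|1_{[0,s]}(D)D(uSg)\|\le2s\|1_{[-s,0]}(D)(ug)\|=o(s).
\]
Thus $(SP-PS)g=-2isSL_ug+o(s)$. We integrate $\frac d{dt}V^*SVf=V^*(SP-PS)Vf$ and use dominated convergence to obtain
\[
V^*\frac{S-1}{is}Vf-\frac{S-1}{is}f\to-2tL_{u_0}f\qquad(s\to0).
\]
A function $f$ lies in $D(X)$ exactly if $(S-1)f/(is)$ stays bounded, and then the limit is $Xf$. The claims follow.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l_poly}]
Let $z=x+i$ and $\psi=V(t)^*e_z\in H^\infty_+$. By \eqref{eq_X}, $\psi$ is orthogonal to $(X-z-2tL_{u_0})f$ whenever $\hat f\in C_c^\infty(0,\infty)$. Hence $i\hat\psi'=(\bar z+2t\xi)\hat\psi-2t\,\widehat{u_0\psi}$ for $\xi>0$, and so
\[
(|\hat\psi|^2)'+2|\hat\psi|^2=4t\Re\big(i\,\widehat{u_0\psi}\,\overline{\hat\psi}\big).
\]
Multiply by $\xi^{2N}$, $N\ge1$, and integrate. Since $\la u_0D^N\psi,D^N\psi\ra$ is real, we get $\|D^N\psi\|\lesssim_N(1+t)\|\psi\|_{H^{N-1}}$. With $v=u(t)$ it follows that
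\begin{equation}\label{eq_crude}
\|L_v^Ne_z\|=\|L_{u_0}^N\psi\|\lesssim_N(1+t)^N,\quad\text{uniformly in }x.
\end{equation}

Put $[v]_j=\sup_x\|v\|_{H^j(x,x+1)}$. By \eqref{eq_ker}, $T_ve_z=qe_z$ with $q=\fv+\overline{\fv(z)}$, and $v=2\Re q-q(z)$ on $\R$. Therefore $[v]_j\lesssim1+\sup_x\|L_ve_{x+i}\|_{H^j}$. In particular, $[v]_0$ is polynomially bounded in $t$.

Suppose that $[v]_j$ is polynomially bounded. The estimates $\|vf\|_{H^l}\lesssim[v]_l\|f\|_{H^{l+3/4}}$ for $l\le j$ and interpolation give
\[
\|f\|_{H^{j+1}}\le C(1+t)^C\big(\|L_v^{j+1}f\|+\|f\|\big).
\]
Taking $f=L_ve_z$ and using \eqref{eq_crude}, we find that $[v]_{j+1}$ is polynomially bounded. This proves the bound on $u(t)$ by induction. Taking $f=V(t)g$ gives the bound on $V(t)$.
\end{proof}

\section{Saturated intervals}\label{s_sat}
In this section $v\in L^\infty$ is real and $L=L_v$. We call an open interval $I$ \emph{saturated} if there is a linear map $W:C_c^\infty(I)\to H^1_+\cap D(X)$ with
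\begin{equation}\label{d_sat}
\|Wg\|=\|g\|,\qquad LWg=W(\lambda g),\qquad XWg=W(ig').
\end{equation}
The second relation implies $F(L)Wg=W(Fg)$. For $\Im z\ge0$, the functional $g\mapsto\la Wg,e_z\ra$ vanishes on all functions $ig'-zg$. Hence there is a number $w(z)$ with
\begin{equation}\label{eq_w}
\la Wg,e_z\ra=w(z)\int g(\lambda)e^{i\lambda z}d\lambda.
\end{equation}
In particular, $Wg=w\check g$ on $\R$. The interval $I$ is also saturated for $v(y+\cdot)$, with the map $g\mapsto w(y+\cdot)\check g$.

\subsection{The basic inequality}
\begin{lem}\label{l_hardy}
Let $\kappa\in\R$ and $f\in H^1_+$ with $f(0)=0$. Then $\zeta=f/x\in L^2_+$ and
\begin{equation}\label{eq_hardy}
\|\zeta-i(L-\kappa)f\|=\|(L-\kappa)f\|.
\end{equation}
In particular, every eigenvalue of $L$ is simple.
\end{lem}
\begin{proof}
Hardy's inequality gives $\zeta\in L^2$. Since $i\hat\zeta'=\hat f$, the function $\hat\zeta$ is constant on $(-\infty,0)$, so it vanishes there. The number $\la(T_v+\kappa)f,\zeta\ra=\int(v+\kappa)x|\zeta|^2$ is real. Therefore
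\[
\Im\la(L-\kappa)f,\zeta\ra=-\frac12\int\frac{(|f|^2)'}x\,dx=-\frac12\|\zeta\|^2,
\]
which is \eqref{eq_hardy}. A two-dimensional eigenspace would contain some $f\ne0$ with $f(0)=0$, contradicting \eqref{eq_hardy}.
\end{proof}

\begin{lem}\label{l_key}
Let $I=(\alpha,\beta)$ be saturated, and let $\phi\in H^1_+$ be orthogonal to $\Ran W$. Then, for $\kappa\in I$ and $x\in\R$,
\begin{equation}\label{eq_key}
|\la\phi,e_x\ra|^2\le|w(x)|^2\Big(\frac1{\kappa-\alpha}+\frac1{\beta-\kappa}\Big)\|(L-\kappa)\phi\|^2.
\end{equation}
\end{lem}
\begin{proof}
By translation, assume $x=0$. Choose real $g,p\in C_c^\infty(I)$ with $\int g=1$ and $p=1$ on a neighbourhood of $\supp g$. Put
\[
c=\la\phi,e_0\ra,\qquad f=\la Wg,e_0\ra\phi-cWg.
\]
Then $f(0)=0$. With $\zeta=f/x$ and $\eta=(L-\kappa)f$, the relations \eqref{d_sat} give
\begin{align*}
\la\zeta,W(ip')\ra&=\la\zeta,XWp\ra=\la f,Wp\ra=-c,\\
\la\eta,W(ip')\ra&=-c\la g,i(\lambda-\kappa)p'\ra=0.
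\end{align*}
By \eqref{eq_hardy}, $|c|=|\la\zeta-i\eta,W(ip')\ra|\le\|\eta\|\|p'\|$. The two terms of $\eta$ are orthogonal, so
\begin{equation}\label{eq_key0}
|c|^2\le\|p'\|^2\Big(|w(0)|^2\|(L-\kappa)\phi\|^2+|c|^2\|(\lambda-\kappa)g\|^2\Big).
\end{equation}
Let $g$ be a bump of width $\tau$ at $\kappa$, so that $\|(\lambda-\kappa)g\|^2=O(\tau)$. Let $p$ approximate the tent function on $I$ with peak at $\kappa$. As $\tau\to0$ we obtain \eqref{eq_key}.
\end{proof}

\begin{lem}\label{l_prop}
$(a)$ If $I$ is saturated, then $\overline{\Ran W}=\Ran1_{\bar I}(L)$.

$(b)$ If $(\alpha,\kappa)$ and $(\kappa,\beta)$ are saturated, then so is $(\alpha,\beta)$, with the same function $w$ as for $(\alpha,\kappa)$.

$(c)$ Let $v_n\to v$ boundedly and locally uniformly. Let $W_n$ be linear maps such that, for each $g\in C_c^\infty(I)$, $W_ng$ is defined for large $n$ and satisfies \eqref{d_sat} for $L_{v_n}$ up to errors $o(1)$. Then $I$ is saturated for $v$.
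\end{lem}
\begin{proof}
$(a)$ The space $\overline{\Ran W}$ reduces $L$ and is contained in $\Ran1_{\bar I}(L)$. Let $\phi\perp\Ran W$ have compact spectral support in $I$. Split it into $O(1/\delta)$ orthogonal pieces $\phi_i$ with spectral supports of length $\delta$. By \eqref{eq_key},
\[
|\phi(x)|\le C_x\,\delta\sum_i\|\phi_i\|\le C_x'\,\delta^{1/2}\|\phi\|,
\]
so $\phi=0$. If $L\phi=\alpha\phi$, the right-hand side of \eqref{eq_key} tends to zero as $\kappa\to\alpha$, so again $\phi=0$. The endpoint $\beta$ is treated in the same way.

$(b)$ Let $W_i$ and $w_i$, $i=1,2$, belong to the two intervals. After a translation, $w_2(0)\ne0$. Put $c=w_1(0)/w_2(0)$. Let $g_i$ be bumps of integral one and width $\delta$, supported in the respective intervals within $2\delta$ of $\kappa$. Then $f=W_1g_1-cW_2g_2$ vanishes at $0$, and \eqref{eq_hardy} gives $\|f/x\|\le2\|(L-\kappa)f\|=O(\delta^{1/2})$. As $\delta\to0$, $f$ converges pointwise to $(2\pi)^{-1/2}(w_1-cw_2)e^{i\kappa x}$. By Fatou's lemma, $w_1=cw_2$.

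For $g$ with short support we have $\|w_1\check g\|=\|g\|=\|w_2\check g\|$, because translating $g$ does not change $|\check g|$. Hence $|c|=1$. The ranges of $W_1$ and $W_2$ are orthogonal, so $g\mapsto w_1\check g$ is an isometry on $L^2(\alpha,\beta)$ that intertwines $\lambda$ and $L$. The last relation in \eqref{d_sat} follows from $x\check g=(ig')^\vee$.

$(c)$ The sequence $W_ng$ is bounded in $H^1$, and $XW_ng$ is bounded in $L^2$. So $W_ng$ is precompact in $L^2$. By a diagonal argument and the asymptotic isometry, a subsequence converges for all $g$. The limit satisfies \eqref{d_sat}, since $D$ and $X$ are closed and $T_{v_n}\to T_v$ strongly.
\end{proof}

\subsection{Classification}
\begin{pro}\label{p_class}
Let $v$ be bounded and uniformly continuous, and let $\Sigma$ be a band set all of whose bands $(\alpha_j,\beta_j)$ are saturated. If $\spec L_v=\Sigma$, then $v\in\cT(\Sigma)$. If $\spec L_v=\Sigma\cup\{\mu\}$ with $\mu\notin\Sigma$, then $v\in\cS_\mu(\Sigma)$.
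\end{pro}
\begin{proof}
Assume first that $\spec L_v=\Sigma$. Let $W_j$ and $w_j$ belong to the $j$-th band. Put $A_j(z)=w_j(z)e^{i\alpha_jz}$ and, for bounded bands, $B_j(z)=w_j(z)e^{i\beta_jz}$. We write $\alpha$ and $\beta$ for the diagonal operators with entries $\alpha_j$ and $\beta_j$. We work in $\Im z\ge1$.

\textit{Step 1: Two identities.} By Lemma \ref{l_prop}$(a)$ and \eqref{eq_w}, with $s=-i(z-\overline{z'})$,
\[
\la F(L)e_{z'},e_z\ra=\sum_jw_j(z)\overline{w_j(z')}\int_{\alpha_j}^{\beta_j}F(\lambda)e^{-s\lambda}d\lambda.
\]
We have $\|e_z\|^2+\|Le_z\|^2\lesssim1/\Im z$, and the band lengths are bounded below. So the case $F=1+\lambda^2$, $z'=z$ shows that $A(z)$ and $\alpha A(z)$ are bounded in $\ell^2$. Since $B_j=e^{i(\beta_j-\alpha_j)z}A_j$, both $B(z)$ and $\beta B(z)$ tend to zero in $\ell^2$ as $\Im z\to\infty$. Taking $F=1$ and $F=\lambda$ and comparing with \eqref{eq_ker}, we find
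\begin{align}
\la A(z),A(z')\ra-\la B(z),B(z')\ra&=1,\label{eq_k0}\\
\la\alpha A(z),A(z')\ra-\la\beta B(z),B(z')\ra&=-\fv(z)-\overline{\fv(z')}.\label{eq_k1}
\end{align}

\textit{Step 2: Independence.} Suppose that $\sum_kd_kB_k(z)=0$ for all $z$, where $d_k/(1+|\beta_k|)\in\ell^2$. Choose $g\ne0$ supported in $(-\ell,0)$, where $\ell$ is the infimum of the band lengths. The series $\sum_kd_kW_k(g(\cdot-\beta_k))$ converges in $H^{-1}_+$. By \eqref{eq_w} it annihilates every $e_z$, so it is zero. Its terms lie in different spectral subspaces of $L$, hence $d=0$. The same argument applies to the $A_j$. In particular, the vectors $A(z)$ and the vectors $B(z)$ span dense subspaces of the respective $\ell^2$ spaces.

\textit{Step 3: The isometry.} By \eqref{eq_k0}, $\|A(z)-A(z')\|=\|B(z)-B(z')\|$. So $A(z)$ converges to some $a$ as $\Im z\to\infty$, and $\alpha a\in\ell^2$. Moreover,
\[
\|a\|=\la A(z),a\ra=1,\qquad\la A(z)-a,A(z')-a\ra=\la B(z),B(z')\ra.
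\]
By Step 2 there is a unitary map $U$ from $\ell^2$ onto $a^\perp$ with
\begin{equation}\label{eq_U}
A(z)=a+UB(z).
\end{equation}
Letting $z'\to i\infty$ in \eqref{eq_k1} shows that $\fv$ has a limit $\fv_\infty$ at $i\infty$, and that $\la A(z),\alpha a\ra=-\fv(z)-\overline{\fv_\infty}$. Hence $\la\alpha a,a\ra=-2\Re\fv_\infty$ and
\begin{equation}\label{eq_v}
2\Re\fv(z)=\la\alpha a,a\ra-2\Re\la A(z),\alpha a\ra.
\end{equation}
Inserting the formula for $\fv$ into \eqref{eq_k1} gives $\la\alpha UB(z),UB(z')\ra=\la\beta B(z),B(z')\ra$. Thus $\alpha UB(z)-U\beta B(z)$ is orthogonal to $a^\perp$. It therefore equals $\la B(z),c\ra a$ with $c=U^*\alpha a$. Applying Step 2 to each component, we obtain
\[
(\alpha_j-\beta_k)U_{jk}=a_j\bar c_k.
\]

\textit{Step 4: The coefficients.} If $a_j=0$, then $A_j\equiv0$ by \eqref{eq_U}, which is impossible. After multiplying the $W_j$ by unimodular constants, we may assume $a_j>0$. The columns of $U$ are unit vectors orthogonal to $a$. So $c_k\ne0$, and the function $m(\kappa)=\sum_ja_j^2/(\alpha_j-\kappa)$ satisfies
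\[
m(\beta_k)=0,\qquad|c_k|^2m'(\beta_k)=1.
\]
Since $m$ increases between its poles, it is negative inside the bands and positive outside $\Sigma$. Thus $m$ and $m_\Sigma$ are Herglotz functions with the same argument almost everywhere on $\R$. Both are asymptotic to $-1/\kappa$ at $i\infty$, so they coincide by the exponential Herglotz representation.

It follows that $U_{jk}=M_{jk}e^{i\theta_k}$ for some phases $\theta_k$. Now \eqref{eq_U} reads $A=a+MZ_\theta A$, and \eqref{eq_v} becomes \eqref{d_wave}. Both sides are harmonic in $\C_+$, so $v\in\cT(\Sigma)$.

\textit{The case of an eigenvalue.} The isolated point $\mu$ is a simple eigenvalue by Lemma \ref{l_hardy}. Let $\tilde v$ be a limit of $v(y_n+\cdot)$ with $|y_n|\to\infty$. By Lemma \ref{l_prop}$(c)$, the bands are saturated for $\tilde v$. By \eqref{eq_src}, $\spec L_{\tilde v}\subset\Sigma\cup\{\mu\}$. The translated eigenfunctions tend weakly to zero, so the eigenprojections tend strongly to zero. By \eqref{eq_src} again, $\mu\notin\spec L_{\tilde v}$. Hence $\tilde v\in\cT(\Sigma)$ by the first case.
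\end{proof}

\section{Approximate Bloch waves}\label{s_app}
In this section and the next, $t$ is large, $x\in\R$ is arbitrary, and
\[
\mu=-\frac x{2t},\qquad v=u(t,x+\cdot),\qquad L=L_v,\qquad\tau=t^{-1/4},\qquad\eps=t^{-1/5}.
\]
Let $\nu$ be the spectral measure of $L$ for $e_0$, that is, $\int|F|^2d\nu=\|F(L)e_0\|^2$. By Lemma \ref{l_lax}, it is supported in $[-\|u_0\|_{L^\infty},\infty)$.

A quantity is \emph{tempered} if it is $O(t^C)$ for some $C$, and \emph{negligible} if it is $O(t^{-N})$ for all $N$. Both are understood uniformly in $x$. For functions, these terms refer to each $H^j$ norm. By interpolation, a tempered function that is negligible in $L^2$ is negligible. We write $\equiv$ for equality up to negligible terms. A function $g(\lambda)$ is \emph{admissible} if it is supported in $[-t^C,t^C]$ and $\|g^{(N)}\|_{L^\infty}\le C_Nt^{C+N/4}$ for all $N$.

An open interval $I\subset[-t^C,t^C]$ is \emph{regular} if one of the following holds:
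\begin{itemize}
\item[(i)] $I$ lies in a Bloch interval of $b_+$, and $I\subset[\mu+\tau,\infty)$;
\item[(ii)] $I$ lies in a Bloch interval of $b_-$, and $I\subset(-\infty,\mu-\tau]$;
\item[(iii)] $I\subset[t^{1/400},\infty)$.
\end{itemize}

\begin{lem}\label{l_quasi}
For every regular $I$ there is a linear map $W:C_c^\infty(I)\to H^\infty_+\cap D(X)$ such that $Wg$ is tempered and
\begin{gather*}
\la Wg,Wg_1\ra\equiv\la g,g_1\ra,\qquad XWg\equiv W(ig'),\\
LWg\equiv W(\lambda g),\qquad F(L)Wg\equiv W(Fg)
\end{gather*}
for admissible $g,g_1\in C_c^\infty(I)$ and admissible $F$. In cases {\rm(i)} and {\rm(ii)}, the formula for $W$ depends only on $t$, $x$, and the Bloch interval.
\end{lem}

\begin{lem}\label{l_meas}
Let $I=(\alpha,\beta)$ be an interval whose $\eps/2$-neighbourhood is regular. There is a tempered number $\rho\ge0$ such that the following hold up to negligible terms. For every interval $I'\subset I$,
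\begin{equation}\label{eq_flat}
\big|\nu(I')-\rho|I'|\big|\le C\rho\eps.
\end{equation}
For every interval $I'\subset[-t^C,t^C]$ disjoint from $I$ and every $\kappa\in I$ with $d=\dist(\kappa,\partial I)\ge\eps$,
\begin{equation}\label{eq_super}
\int_{I'}\frac{d\nu(\lambda)}{(\lambda-\kappa)^2}\le\rho\Big(1+\frac{C\eps}d\Big)\Big(\frac1{\kappa-\alpha}+\frac1{\beta-\kappa}\Big).
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{l_quasi}]
For the moment we only require $\|g^{(N)}\|_{L^\infty}\le C_Nt^{C+N/2}$. Set
\[
\mathcal Gg(y)=(2\pi)^{-1/2}\int g(\lambda)e^{i((y-x)\lambda-t\lambda^2)}d\lambda.
\]
Then $D\mathcal Gg=\mathcal G(\lambda g)$ and $(y-x)\mathcal Gg=\mathcal G(ig'+2t\lambda g)$. We construct $W_0$ with
\begin{equation}\label{eq_W0}
\begin{gathered}
\la W_0g,W_0g_1\ra\equiv\la g,g_1\ra,\qquad L_{u_0}W_0g\equiv W_0(\lambda g),\\
(X-x)W_0g\equiv W_0(ig'+2t\lambda g).
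\end{gathered}
\end{equation}

In case (i), let $I\subset[\lambda_j,\lambda_j+k_+]$ and put $W_0g=\varphi_je^{-i\lambda_jy}\mathcal Gg$. By \eqref{eq_bloch}, the relations \eqref{eq_W0} hold exactly with $b_+$ in place of $u_0$. So it suffices to show that $(u_0-b_+)W_0g$ is negligible. For $y\ge t\tau$ this follows from \eqref{as_data}. For $y\le t\tau$, the phase in $\mathcal Gg$ has $\lambda$-derivative $y-2t(\lambda-\mu)$, whose modulus is $\gtrsim t^{3/4}+|y|$. Its second derivative is $-2t$. Each integration by parts thus gains a factor $t^{1/2}/(t^{3/4}+|y|)$, and the claim follows. Case (ii) is symmetric.

In case (iii), let $\Theta'=u_0$. Choose a smooth $\vartheta$ that vanishes on $(-\infty,0]$ and equals one on $[1,\infty)$. Put $W_0g=\vartheta(D)(e^{i\Theta}\mathcal Gg)$. Since $e^{i\Theta}\in C_b^\infty$, its part with frequencies of size at least $\frac12t^{1/400}$ is negligible in $L^\infty$. The function $\mathcal Gg$ has frequencies at least $t^{1/400}$. Hence $(1-\vartheta(D))(e^{i\Theta}\mathcal Gg)$ and $\vartheta'(D)(e^{i\Theta}\mathcal Gg)$ are negligible. Now \eqref{eq_W0} follows from $(D-u_0)e^{i\Theta}=e^{i\Theta}D$.

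Let $g$ and $F$ be admissible. For $|s|\le t^{1/2}$, the functions $e^{is\lambda}g$ belong to the wider class used above. Duhamel's formula then gives $e^{isL_{u_0}}W_0g\equiv W_0(e^{is\lambda}g)$. The integral of $|\hat F(s)|$ over $|s|>t^{1/2}$ is negligible, so $F(L_{u_0})W_0g\equiv W_0(Fg)$. By Lemmata \ref{l_lax} and \ref{l_poly}, the map $Wg=(V(t)W_0g)(x+\cdot)$ has all the stated properties.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l_meas}]
Let $W$ belong to the $\eps/2$-neighbourhood $\tilde I$ of $I$. An admissible function on $\tilde I$ with integral zero has the form $ip'$ with $p$ admissible, and $W(ip')\equiv XWp$ vanishes at $0$. Hence there is a tempered number $w$ with $\la Wg,e_0\ra\equiv w\int g$ for all admissible $g$. Put $\rho=|w|^2$.

The derivation of \eqref{eq_key0} uses \eqref{d_sat} and the orthogonality of $\phi$ finitely many times. It uses them only for $g$, $p$, $p'$, and their products with powers of $\lambda$. If $g,p$ are admissible and $\phi$ is tempered, all norms in that derivation are tempered. So \eqref{eq_key0} remains true up to a negligible term.

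Let $(\alpha',\beta')$ be $I$ or $\tilde I$, and let $\kappa$ lie in it at distance $d'\ge\eps/4$ from the endpoints. Take for $g$ a bump of width $\tau$ at $\kappa$. Take for $p$ a trapezoid supported in $[\alpha'+\tau,\beta'-\tau]$ and smoothed at scale $\tau$. Since $\tau/d'\to0$, the last term in \eqref{eq_key0} can be absorbed. We obtain, up to a negligible term,
\begin{equation}\label{eq_key1}
|\la\phi,e_0\ra|^2\le\rho\Big(1+\frac{C\tau}{d'}\Big)\Big(\frac1{\kappa-\alpha'}+\frac1{\beta'-\kappa}\Big)\|(L-\kappa)\phi\|^2.
\end{equation}
This holds for each tempered $\phi$ with $\la\phi,Wq\ra\equiv0$ for all admissible $q$ supported in $[\alpha'+\tau,\beta'-\tau]$.

To prove \eqref{eq_super}, use \eqref{eq_key1} on $I$ with $\phi=1_{I'}(L)(L-\kappa)^{-2}e_0$. Choose an admissible $F$ that is supported in $I$ and equals one on $[\alpha+\tau,\beta-\tau]$. Then $Wq\equiv F(L)Wq$, so the orthogonality condition holds. Both $\la\phi,e_0\ra$ and $\|(L-\kappa)\phi\|^2$ equal the left-hand side of \eqref{eq_super}, and the claim follows.

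To prove \eqref{eq_flat}, let $F$ be admissible with $0\le F\le1$ and support in $[\kappa-\tau,\kappa+\tau]$. Put
\[
\phi_1=F(L)e_0-\bar wWF,\qquad\phi=F(L)\phi_1,\qquad\Delta=\int F^2d\nu-\rho\int F^2d\lambda.
\]
For admissible $q$ we have $\la F(L)e_0,Wq\ra\equiv\bar w\int F\bar q$. Hence $\phi_1$ and $\phi$ are orthogonal to $Wq$ up to negligible terms, and $\|\phi_1\|^2\equiv\Delta\equiv\la\phi,e_0\ra$. Also $\|(L-\kappa)\phi\|\le\tau\|\phi_1\|$. So \eqref{eq_key1} on $\tilde I$ gives $0\le\Delta\le C\rho\tau^2/d'$, up to negligible terms.

Now take such functions $F_i$ centred on a lattice of spacing $\tau$, with $\sum_iF_i^2=1$ on $I$. The errors $\Delta_i$ sum to $O(\rho\tau\log t)$. Comparing $1_{I'}$ from above and below with partial sums of the $F_i^2$ costs a further $O(\rho\tau)$. Since $\tau\log t\le\eps$, this proves \eqref{eq_flat}.
\end{proof}

\section{Uniform bounds}\label{s_bnd}
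This section contains the central estimate.

\begin{pro}\label{p_bnd}
There are constants $E_0$, $t_0$, and $C$ such that, for all $t\ge t_0$, $x\in\R$, and $E_0\le E\le t^{1/400}$,
\begin{equation}\label{eq_trace}
\big|u(t,x)-\nu((-\infty,E])+E\big|\le CE^{-2}\qquad\text{and}\qquad|u(t,x)|\le C.
\end{equation}
\end{pro}

\begin{cor}\label{c_comp}
If $t_n\to\infty$ and $x_n\in\R$, then a subsequence of $u(t_n,x_n+\cdot)$ converges locally uniformly to a bounded uniformly continuous function.
\end{cor}

\begin{proof}[Proof of Proposition \ref{p_bnd}]
Negligible terms are summed only polynomially many times, so we omit them. Let $k=\min k_\pm$. Let $\mathcal B$ consist of the point $\mu$, the parts below $\mu$ of the gaps $[\lambda_{j-1}+k_-,\lambda_j]$ of $b_-$, and the parts above $\mu$ of the corresponding gaps of $b_+$. Closed gaps count as points. Choose $\Lambda\in[t^{1/400},t^{1/400}+k]$ with $\dist(\Lambda,\mathcal B)\ge k/20$.

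\textit{Step 1: Energies above $\Lambda$.} By Lemma \ref{l_poly} we can fix $K=t^C$ with $K\ge\|v\|_{C^1}+t$. For $R\ge2K$ put
\[
T(R)=R^2\int\frac{d\nu}{(\lambda+R)^2}=R^2\|(L+R)^{-1}e_0\|^2.
\]
Let $G=(D+R)^{-1}$, so that $\|Ge_0\|^2=1/R$. The Neumann series gives $T(R)\le4R$ and
\[
T(R)=R+2R^2\Re\la vGe_0,G^2e_0\ra+O(K^2/R).
\]
We have $\la Ge_0,G^2e_0\ra=1/(2R^2)$ and $|v(y)-v(0)|\le2K|y|^{1/4}$. By scaling, $\||y|^{1/4}G^2e_0\|=CR^{-7/4}$. Hence
\begin{equation}\label{eq_T}
T(R)=R+v(0)+O(K^2R^{-1/4}).
\end{equation}

Now fix $R=K^{12}$ and let $I_\infty=(\Lambda+\eps,R^3)$. Lemma \ref{l_meas} applies to this interval; call its density $\rho_\infty$. The bounds $T(2K)\le8K$ and $T(R^3)\le4R^3$ imply
\[
\nu((-\infty,K])\lesssim K,\qquad R^2\int_{[R^3,\infty)}\frac{d\nu}{(\lambda+R)^2}\lesssim\frac1R.
\]
With \eqref{eq_flat} this gives $T(R)=\rho_\infty(R+O(K))+O(K)$. Thus $\rho_\infty=1+O(K/R)$ by \eqref{eq_T}.

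Next, $2T(R)-T(2R)=\int\Phi\,d\nu$, where
\[
\Phi(\lambda)=\frac{2R^2}{(\lambda+R)^2}-\frac{4R^2}{(\lambda+2R)^2}.
\]
This function equals $1+O(K/R)$ on $[-K,K]$. On $[0,\infty)$ it has integral zero and variation $O(1)$. So \eqref{eq_T} and \eqref{eq_flat} yield
\begin{equation}\label{eq_top}
v(0)=\nu((-\infty,\Lambda+\eps])-\Lambda+O(\eps).
\end{equation}

\textit{Step 2: Crossing one window.} Let $I=(\alpha,\beta)$ and $I'=(\alpha',\beta')$ be as in Lemma \ref{l_meas}, with densities $\rho$ and $\rho'$. Assume that both have length at least $\ell$ and that $0\le\alpha'-\beta\le\delta$, where $\delta\ge\eps$ and $\delta/\ell$ is small. We claim that
\begin{equation}\label{eq_step}
|\rho-\rho'|\le C\sqrt{\delta/\ell}\,\min(\rho,\rho'),\qquad\nu([\beta,\alpha'])\le C\delta\rho.
\end{equation}
Put $d=\sqrt{\delta\ell}$ and apply \eqref{eq_super} with $\kappa=\beta-d$. We bound its left-hand side from below by \eqref{eq_flat} on $I'$ and integration by parts. This gives
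\[
\rho'\Big(\frac1{d+\delta}-\frac1\ell-\frac{C\eps}{d^2}\Big)\le\rho\Big(1+\frac{C\eps}d\Big)\Big(\frac1d+\frac2\ell\Big).
\]
Multiplying by $d$, we get $\rho'\le(1+C\sqrt{\delta/\ell})\rho$. The reverse bound is symmetric. The second claim follows from \eqref{eq_super} with $\kappa=\beta-\delta$.

\textit{Step 3: The chain.} Let $E_0$ be large. Consider $I_\infty$ together with those components of
\[
\{\lambda<\Lambda-\eps:\dist(\lambda,\mathcal B)>\eps\}
\]
that lie in $(E_0/2,\infty)$. Lemma \ref{l_meas} applies to each of them. We call the sets between consecutive intervals windows. There are $O(1)$ windows per unit length. The gaps of $b_\pm$ decay rapidly, and $\eps\lesssim\Lambda^{-64}$. So a window near $\lambda$ has length $O(\lambda^{-64})$.

All intervals have length at least $k/30$, with at most two exceptions. These are adjacent to the window containing $\mu$. If exceptions occur, then $\mu$ is large. For some $\delta_1\in\{\mu^{-64},\mu^{-32},\mu^{-16}\}$, neither of their lengths lies in $(\delta_1,\delta_1^{1/2}]$. We absorb the exceptional intervals of length at most $\delta_1$ into the windows. The affected windows then have length $O(\delta_1)$, and their neighbours have length at least $\delta_1^{1/2}$.

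Thus, at every window near $\lambda$, Step 2 applies with $\delta\lesssim\lambda^{-16}$ and $\delta/\ell\lesssim\lambda^{-8}$. We descend from $I_\infty$ using \eqref{eq_step}. The interval near $\lambda$ has density $1+O(\lambda^{-3})$, and the window near $\lambda$ has mass $O(\lambda^{-16})$. Summing with \eqref{eq_flat}, we obtain for $E_0\le E\le t^{1/400}$
\[
\nu((E,\Lambda+\eps])=\Lambda-E+O(E^{-2}+\Lambda\eps).
\]
Since $\Lambda\eps\lesssim E^{-2}$, this and \eqref{eq_top} prove the first bound in \eqref{eq_trace}.

Finally, one of the intervals has length at least $k/30$ and lies in $[E_0,E_0+C]$. Apply \eqref{eq_super} to it, with $\kappa$ its midpoint and $I'=[-\|u_0\|_{L^\infty},E_0]$. This gives $\nu((-\infty,E_0])\le C$. The second bound now follows from the first with $E=E_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c_comp}]
Fix $E\ge E_0$ and put $F(\lambda)=\min\{1,(E+1-\lambda)_+\}$. Averaging \eqref{eq_trace} over $[E,E+1]$ gives, for large $t$,
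\[
u(t,x)=\la F(L_{u(t)})e_x,e_x\ra-E-\tfrac12+O(E^{-2}).
\]
Since $u(t)$ is bounded, $F(L_{u(t)})$ maps $H^{-1}_+$ to $H^1_+$ with norm at most $C_E$. Also $\|e_x-e_{x'}\|_{H^{-1}}\lesssim|x-x'|^{1/2}$. Hence
\[
|u(t,x)-u(t,x')|\le C_E|x-x'|^{1/2}+CE^{-2}
\]
for all large $t$. As $E$ is arbitrary, the Arzel\`a-Ascoli argument applies.
\end{proof}

\section{Isolated eigenvalues}\label{s_eig}
The following two lemmata locate the solitons.

\begin{lem}\label{l_ess}
Every point of $\spec L_{u_0}\setminus(\Sigma_-\cup\Sigma_+)$ is an isolated eigenvalue.
\end{lem}

\begin{lem}\label{l_loc}
Let $\|v\|_{L^\infty}\le N$. Let $\mu$ be an eigenvalue of $L_v$ at distance at least $d$ from the rest of the spectrum, with normalized eigenfunction $\phi$. There are $R,c>0$, depending only on $N$ and $d$, and $y\in\R$ such that $\|\phi/(x-y+iR)\|\ge c$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{l_ess}]
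Let $\mu\notin\Sigma_-\cup\Sigma_+$, $\phi_n\rightharpoonup0$, and $(L_{u_0}-\mu)\phi_n\to0$. By Weyl's criterion, it suffices to show $\phi_n\to0$. We drop the index $n$ and write $\approx$ for equality up to $o(1)$ in $L^2$. Put
\[
G=\Pi_-(u_0\phi),\qquad\phi^\pm=\chi_\pm\phi,\qquad G^\pm=\chi_\pm G.
\]
Both $\phi$ and $G$ tend to zero weakly in $H^1$, hence locally uniformly. Therefore
\begin{equation}\label{eq_pm}
(D-b_\pm-\mu)\phi^\pm\approx-G^\pm.
\end{equation}
The commutators $[p(D),\chi_\pm]$ are compact if $p'\in C_c^\infty$. So, for each $\delta>0$, we have $1_{(-\infty,-\delta)}(D)\phi^\pm\approx0$ and $1_{(\delta,\infty)}(D)G^\pm\approx0$.

Fix $\delta<\min k_\pm/2$ such that $[\mu-\delta,\mu+\delta]$ is disjoint from $\Sigma_-\cup\Sigma_+$. For $|\xi|<\delta$ consider the periodic functions
\[
\Phi^\pm(\xi)=\sum_{j\ge0}\widehat{\phi^\pm}(\xi+jk_\pm)e^{ijk_\pm y}.
\]
Evaluating \eqref{eq_pm} at the frequencies $\xi+jk_\pm$, $j\ge0$, we get
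\[
(L_{b_\pm}^{\rm per}+\xi-\mu)\Phi^\pm(\xi)\approx-\widehat{G^\pm}(\xi)\cdot1,
\]
where the error is also square integrated in $\xi$. Let $P=p(D)$, where $p\in C_c^\infty(-\delta,\delta)$ is real and equals one near $0$. Then $P\phi^\pm\approx-m_{b_\pm}(\mu-D)PG^\pm$.

Since $\phi\in L^2_+$ and $G\perp L^2_+$, we have $\la P\phi,PG\ra=0$. The cross terms $\la P\phi^\pm,PG^\mp\ra$ tend to zero, because $[P,\chi_\pm]$ is compact and $\chi_+\chi_-$ has compact support. Thus
\[
\sum_\pm\big\la m_{b_\pm}(\mu-D)PG^\pm,PG^\pm\big\ra\to0.
\]
Both symbols are positive, so $PG^\pm\approx0$ and $P\phi^\pm\approx0$. It follows that $\Pi_-\phi^\pm\approx0$ and $\Pi G^\pm\approx0$. Now \eqref{eq_pm} gives $(L_{b_\pm}-\mu)\Pi\phi^\pm\approx0$, and hence $\phi^\pm\approx0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l_loc}]
Fix $R>4d^{-1}(1+N/d)$. For $p=y+iR$ let $q=(x-\bar p)^{-1}$. Choose $y$ such that $\omega:=\|q\phi\|$ is at least half of its supremum over $y$. Then $\phi$ has mass $O_R(\omega^2)$ on each unit interval. Splitting at $|x-y|=\omega^{-2}$, we get $\int|q||\phi|^2\le C_R\,\omega^2\log(2+1/\omega)$. If $\omega$ is below a constant $c(R)$, this integral is at most $\omega/4$. We show that this is impossible.

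Let $G=\Pi_-(v\phi)$, which extends holomorphically to the lower half-plane. Then $(D-v-\mu)\phi=-G$. For $f_1=q\phi$ and $f_2=\Pi(\bar q\phi)=\bar q(\phi-\phi(p))$ we compute
\begin{align*}
(L_v-\mu)f_1&=(Dq)\phi-G(\bar p)q,\\
(L_v-\mu)f_2&=\Pi((D\bar q)\phi)+\phi(p)\Pi(v\bar q).
\end{align*}
The eigenvalue is simple, so $\|f_i\|\le d^{-1}\|(L_v-\mu)f_i\|+\omega/4$. We also have $|Dq|\le|q|/R$ and $\omega\le\|f_2\|+|\phi(p)|\|q\|$. It follows that
\[
\omega\le2d^{-1}|G(\bar p)|\|q\|,\qquad\omega\le2(1+N/d)|\phi(p)|\|q\|.
\]
The function $\bar\phi G$ belongs to the $L^1$ Hardy space of the lower half-plane, and $\Im(\bar\phi G)=\frac12(|\phi|^2)'$. By Cauchy's formula,
\[
|\phi(p)G(\bar p)|=\frac1{2\pi}\Big|\int q\,(|\phi|^2)'dx\Big|\le\frac{\omega^2}{2\pi}.
\]
Since $\|q\|^2=\pi/R$, we arrive at $R\le2d^{-1}(1+N/d)$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{t_main}}\label{s_proof}
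Part $(a)$ follows from Lemma \ref{l_poly} and Proposition \ref{p_bnd}. The compactness in part $(b)$ is Corollary \ref{c_comp}. It remains to identify the limits.

\subsection{Local limits}\label{ss_lim}
Let $v_n=u(t_n,x_n+\cdot)\to v$ locally uniformly, with $-x_n/(2t_n)\to\mu$.

First, we show that the bands of $\Sigma(\mu)$ are saturated. Let $I$ be the part above $\mu$ of an open Bloch interval of $b_+$, or the part below $\mu$ of an open Bloch interval of $b_-$. A fixed $g\in C_c^\infty(I)$ is admissible, and for large $n$ it is supported in a regular interval. By Lemmata \ref{l_quasi} and \ref{l_prop}$(c)$, $I$ is saturated for $v$. Each band of $\Sigma(\mu)$ is a locally finite union of the closures of such intervals. So its interior is saturated by Lemma \ref{l_prop}$(b)$. In particular, $\Sigma(\mu)\subset\spec L_v$.

Next, we show that
\begin{equation}\label{eq_incl}
\spec L_v\subset\Sigma(\mu)\cup\{\mu\}.
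\end{equation}
Let $\lambda\in\spec L_v$ with $\lambda>\mu$; the case $\lambda<\mu$ is symmetric. There is $\delta>0$ with $x_n+2t_n\lambda\ge2t_n\delta$ for large $n$. Given $\eta>0$, choose a unit vector $\phi$ with $\hat\phi\in C_c^\infty(0,\infty)$ and $\|(L_v-\lambda)\phi\|<\eta$. Put $\phi_n=V(t_n)^*\phi(\cdot-x_n)$. By Lemma \ref{l_lax}, for large $n$,
\[
\|(L_{u_0}-\lambda)\phi_n\|<\eta,\qquad\|(X-x_n-2t_nL_{u_0})\phi_n\|=\|X\phi\|.
\]
Hence $\|(X-x_n-2t_n\lambda)\phi_n\|\le2t_n\eta+O(1)$. So the $L^2$ norm of $\phi_n$ on $(-\infty,t_n\delta]$ is at most $2\eta/\delta+o(1)$. By \eqref{as_data},
\[
\|(L_{b_+}-\lambda)\phi_n\|\le C_\delta\,\eta+o(1).
\]
As $\eta$ is arbitrary, $\lambda\in\Sigma_+$. This proves \eqref{eq_incl}.

By Proposition \ref{p_class}, $v\in\cT(\Sigma(\mu))$ unless $\mu\in\spec L_v\setminus\Sigma(\mu)$. In that case $v\in\cS_\mu(\Sigma(\mu))$. Then $\mu$ is not an interior point of $\Sigma_-$ or of $\Sigma_+$, by \eqref{d_splice}. Moreover, $\mu\in\spec L_{u_0}$ by Lemma \ref{l_lax} and \eqref{eq_src}. Lemma \ref{l_ess} gives $\mu\in\cE$, which completes part $(b)$.

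\subsection{Solitons}
Let $\mu\notin\Sigma_-\cup\Sigma_+$ be an eigenvalue of $L_{u_0}$ with normalized eigenfunction $\phi$. It is simple and isolated by Lemmata \ref{l_hardy} and \ref{l_ess}. Choose a bounded continuous $F$ with $F(\mu)=1$ that vanishes on the rest of $\spec L_{u_0}$. Let $x_\mu(t)$ be the point $y$ that Lemma \ref{l_loc} provides for $u(t)$ and $V(t)\phi$. By part $(a)$, the constants $R$ and $c$ do not depend on $t$.

Let $t_n\to\infty$ and put
\[
v_n=u(t_n,x_\mu(t_n)+\cdot),\qquad\phi_n=(V(t_n)\phi)(x_\mu(t_n)+\cdot).
\]
Along a subsequence, $-x_\mu(t_n)/(2t_n)\to\mu'$, $v_n\to v$, and $\phi_n\rightharpoonup\phi_\infty$ in $H^1$. Then $\phi_n/(x+iR)$ converges in $L^2$, so $\phi_\infty\ne0$. Moreover, $L_v\phi_\infty=\mu\phi_\infty$. By \eqref{eq_incl} for $\mu'$, we must have $\mu'=\mu$. This shows that $x_\mu(t)=-2\mu t+o(t)$ and $v\in\cS_\mu(\Sigma(\mu))$. The same holds after bounded translations.

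By \eqref{eq_src}, $\la\phi_\infty,\phi_n\ra\phi_n=F(L_{v_n})\phi_\infty\to\phi_\infty$. Hence $\phi_n$ converges strongly. If $|x_n-x_\mu(t_n)|\to\infty$, it follows that $(V(t_n)\phi)(x_n+\cdot)\rightharpoonup0$. By \eqref{eq_src}, every limit $\tilde v$ of $u(t_n,x_n+\cdot)$ then satisfies $F(L_{\tilde v})=0$. Thus $\mu\notin\spec L_{\tilde v}$, and $\tilde v\in\cT(\Sigma(\mu))$ by Section \ref{ss_lim}. This proves part $(c)$. \qed

\begin{proof}[Proof of Corollary \ref{c_main}]
The convergence follows from part $(b)$ by a subsequence argument. A bounded band of $\Sigma(\mu)$ that does not contain $\mu$ is a union of Bloch intervals of $b_-$ or of $b_+$. So its length lies in $\Z k_-\cup\Z k_+$.

On each line $\Im z=\eta>0$, the Neumann series in \eqref{d_wave} converges uniformly. Each of its terms is a uniform limit of trigonometric polynomials with frequencies in $\Z k_-+\Z k_++\Z k_*$. A bounded uniformly continuous function is the uniform limit of its Poisson extensions as $\eta\to0$. So $v$ is almost periodic with frequencies in the same module.
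\end{proof}

\end{document}
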